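\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\sech}{sech}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\title[A single bipodal phase above the Erd\H{o}s--R\'enyi curve]{The oversaturated edge-triangle model is a single bipodal phase for edge density at least 1/2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the edge-triangle model at every edge density $e\ge 1/2$ and every triangle density $e^3<t<e^{3/2}$. The entropy-maximizing graphon is unique and bipodal, is determined by two explicit equations together with the constraints, and depends analytically on $(e,t)$. This proves a conjecture of Radin, Ren and Sadun on a region that makes up about half of the phase space. It follows that, for every $p$, the minimizers of the upper tail problem for triangles in $G(n,p)$ have at most two blocks once the target triangle density is at least $2^{-3/2}$.
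\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{Results}
We determine the structure of a typical large graph that contains at least half of the possible edges and has more triangles than an Erd\H{o}s--R\'enyi graph of the same density. No parameter is assumed to be small.

For a graphon $g$, that is, a symmetric measurable map $[0,1]^2\to[0,1]$, put
\[
\eps(g)=\iint g,\qquad \tau(g)=\iiint g(x,y)g(y,z)g(z,x),\qquad S(g)=\iint H(g),
\]
where $H(v)=-v\ln v-(1-v)\ln(1-v)$. Let $B(e,t)$ be the maximum of $S$ subject to $\eps=e$ and $\tau=t$. This maximum is attained, and a graphon attaining it is called \emph{optimal}. Up to normalization, $B(e,t)$ is the exponential growth rate of the number of graphs with densities near $(e,t)$, and all but an exponentially small fraction of these graphs are close to an optimal graphon \cite{CV,RS1}. Uniqueness is always understood up to relabeling of $[0,1]$.

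The \emph{bipodal} graphon with parameters $(c,q,d,r)$ equals $r$ on $[0,c]^2$, $q$ on $(c,1]^2$, and $d$ elsewhere. Set
\[
L(v)=\ln\frac{v}{1-v},\qquad T(f,F)=\ln\frac{1-f}{1-F}-\frac{f+F}{2}\big(L(F)-L(f)\big),
\]
and
\[
\Omega=\{(e,t):\ \tfrac12\le e<1,\ \ e^3<t<e^{3/2}\}.
\]
The curve $t=e^3$ is the Erd\H{o}s--R\'enyi curve, and $t=e^{3/2}$ is the upper boundary of the achievable region.

\begin{theorem}\label{main}
For every $(e,t)\in\Omega$ the optimal graphon is unique and bipodal. Its parameters are the only solution, with $0<c<1$, $0<q<d<r<1$ and $d\le\frac12$, of $\eps=e$, $\tau=t$ and
\begin{gather}
\frac{L(d)-L(q)}{L(r)-L(d)}=\frac{(1-c)\,q\,(d-q)+c\,d\,(r-d)}{(1-c)\,d\,(d-q)+c\,r\,(r-d)},\label{E1}\\
(1-c)\,T(q,d)+c\,T(d,r)=0.\label{E2}
\end{gather}
They are real analytic functions of $(e,t)$, and $c>\frac12$ and $d<\frac12<r$.
\end{theorem}

As in \cite{NRS2}, a \emph{phase} is a maximal connected open set on which the optimal graphon is unique and $B$ and all subgraph densities are analytic.

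\begin{corollary}\label{phase}
The interior of $\Omega$ lies in one phase. In particular, for $e>\frac12$ there is no phase transition strictly between the Erd\H{o}s--R\'enyi curve and the upper boundary.
\end{corollary}

Our second result concerns $G(n,p)$ conditioned to have many triangles. Let
\[
I_p(g)=-S(g)-\eps(g)\ln p-(1-\eps(g))\ln(1-p).
\]
Chatterjee and Varadhan \cite{CV} proved that for $p^3<t<1$ the probability that $G(n,p)$ has triangle density at least $t$ is $\exp(-\binom n2(\min_{\tau\ge t}I_p+o(1)))$, and that the conditioned graph is close to a minimizer.

\begin{theorem}\label{tail}
Let $0<p<1$, $p^3<t<1$ and $t\ge 2^{-3/2}$. Every minimizer of $I_p$ subject to $\tau\ge t$ is constant or bipodal, and
\[
\min_{\tau\ge t}I_p=\min_{t^{2/3}\le e\le t^{1/3}}\big[-B(e,t)-e\ln p-(1-e)\ln(1-p)\big].
\]
\end{theorem}

\subsection{Background}
On the basis of simulations, Radin, Ren and Sadun \cite{RRS} conjectured that the region above the Erd\H{o}s--R\'enyi curve is one bipodal phase; see also \cite{KRRS3}. The phases established so far are thin neighborhoods, of unspecified width, of curves on which the optimizer was already known. Kenyon, Radin, Ren and Sadun \cite{KRRS2} treated $t$ slightly above $e^3$ for $e\ne\frac12$. Neeman, Radin and Sadun treated $t$ slightly below $e^3$ for $e>\frac12$ \cite{NRS1}, and a neighborhood of the segment $e=\frac12$, $0<t<\frac18$ \cite{NRS2}. Radin and Sadun \cite{RS3} treated neighborhoods of the boundary of the achievable region. They left open whether their phase at the upper boundary is the one found in \cite{KRRS2}. Corollary \ref{phase} says that it is, for $e>\frac12$. The set $\Omega$ has area $0.0949\ldots$, which is $63\%$ of the region above the Erd\H{o}s--R\'enyi curve and about half of the whole achievable region.

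For the upper tail, Lubetzky and Zhao \cite{LZ} determined when the minimizer is constant, and asked whether it has two blocks otherwise. Lim, Im, Kim, Nam and Yang \cite{LIKNY} recently proved this, for all regular graphs, near the boundary of the constant regime away from one exceptional point, and along a curve ending at that point. Theorem \ref{tail} answers the question for triangles, for all $p$, in the range $t\ge2^{-3/2}$. A general statement that optimizers are step functions for almost all constraints, under regularity hypotheses, appears in \cite{ARW}. We do not use it.

Our starting point is the \emph{worth} of a row of a graphon, introduced by Radin and Sadun \cite{RS3}. We order the rows by the standard supermodularity argument \cite{Top}; monotonicity of optimizers was used for star models in \cite{KRRS1}. The main new step is an estimate that compares the two highest rows using the stability of all the others.

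\section{Definitions and Notation}\label{sec:def}

We write $\e$ for the base of the natural logarithm, and
\[
\sigma(v)=\frac{\e^v}{1+\e^v},\quad K(v)=\ln(1+\e^v),\quad \sh(v)=\frac{\sinh v}{v},\quad \kappa(h)=\frac3h\Big(\coth h-\frac1h\Big).
\]
The function $\sh$ is log-convex, and increasing on $[0,\infty)$. Also $h\kappa(h)$ is increasing. The expansion $\kappa(h)=\sum_{n\ge1}6/(h^2+n^2\pi^2)$ shows that $\kappa$ is decreasing and, by Jensen's inequality, that $1/\kappa(h)\le1+h^2/15$.

To an interval $[\beta,\gamma]$ we attach the quantities
\begin{gather*}
f=\sigma(\beta),\quad F=\sigma(\gamma),\quad \Delta=F-f,\quad h=\frac{\gamma-\beta}2,\quad s=\frac{\Delta}{2h},\\
w=\int_{\beta/2}^{\gamma/2}\tanh v\,dv,\quad k=h+w,\quad \rho=\e^{-k},\quad T=T(f,F),\quad \theta=\frac{T}{2h\Delta}.
\end{gather*}
Thus $T$ is the error of the trapezoid rule for $\int_\beta^\gamma\sigma$. The number $w$ has the sign of $\beta+\gamma$, and $|w|<h$ and $|w|\le h|\beta+\gamma|/4$. Direct computation gives
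\begin{gather}
k=K(\gamma)-K(\beta),\quad \frac Ff=\e^{h-w},\quad \rho=\frac{1-F}{1-f},\quad 1-\rho=\frac{\Delta}{1-f}=F(1-\e^{-2h}),\label{id1}\\
f+F-1=\frac{\sinh w}{\sinh h},\quad \Delta=\frac{\cosh h-\cosh w}{\sinh h},\quad T=w-h\frac{\sinh w}{\sinh h},\label{id2}\\
s/\sigma'(\beta)=\sh(h)\e^{-w},\qquad s/\sigma'(\gamma)=\sh(h)\e^{w}.\label{id3}
\end{gather}

\begin{lemma}\label{theta}
$\theta$ has the sign of $w$, and $\kappa(h)|w|\le6|\theta|\le|w|$.
\end{lemma}

\begin{proof}
Expand \eqref{id2} in power series. Then $2\theta/w$ is the average of $1/(2n+1)$ over $n\ge1$ with weights $(h^{2n}-w^{2n})/(2n)!$, so it is at most $\frac13$. Since $(1-(w/h)^{2n})/n$ decreases in $n$, it is at least the average with weights $nh^{2n}/(2n)!$, which is $\kappa(h)/3$.
\end{proof}

The proof of Theorem \ref{main} has four stages.
\begin{itemize}
\item Section \ref{sec:apriori} shows that the rows of an optimal graphon are totally ordered, and that any two rows satisfy a trapezoid identity.
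\item Section \ref{sec:pointwise} assumes that the two highest rows are joined with probability at least $\frac12$, and derives pointwise inequalities.
\item Section \ref{sec:cost} integrates these inequalities to a contradiction. It then follows at once that there are only two rows.
\item Section \ref{sec:unique} shows that the relevant bipodal critical points are nondegenerate, and that exactly one lies over each point of $\Omega$.
\end{itemize}

\section{A priori structure}\label{sec:apriori}

Fix $(e,t)\in\Omega$ and an optimal graphon $g$. We also write $g$ for the associated integral operator, and $g_x=g(x,\cdot)$ for a row. The next lemma is the worth theorem of \cite{RS3}, with the sign of the multiplier determined and without the nonsingularity hypothesis made there.

\begin{lemma}\label{worth}
There are $a\in\mathbb R$ and $b>0$ such that almost every row of $g$ maximizes
\[
W(f)=2\int\big(H(f)+af\big)+b\ip{f}{gf}
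\]
over all measurable $f:[0,1]\to[0,1]$.
\end{lemma}

\begin{proof}
No graphon has $\eps=e$, $\tau>t$ and $S>S(g)$. Otherwise a convex combination of it with the constant $e$ would have $\tau=t$ and, by concavity, entropy greater than $S(g)$.

Let $v(f)=(2\int f,\,3\ip f{gf},\,2\int H(f))$ and $\bar v=\int v(g_x)\,dx$. Shrink $g$ by a factor $1-\eta$ and add new vertices of total mass $\eta$, a fraction $p_i$ of which have row $f_i$. This changes $(\eps,\tau,S)$ by $\eta(\sum p_iv(f_i)-\bar v)+O(\eta^2)$. The rows $0$ and $1$ move $\eps$ in opposite directions, so a small admixture of them can correct an $O(\eta^2)$ error in $\eps$. Hence the convex hull of the vectors $v(f)-\bar v$ misses $\{0\}\times(0,\infty)^2$. Separating these two sets gives $(a,b,s_0)\ne0$ with $b,s_0\ge0$ such that
\[
W(f)=2\int(s_0H(f)+af)+b\ip f{gf}
\]
is always at most $\int W(g_x)\,dx$. So almost every row is a maximizer. If $b=0$ the only maximizer is a constant, which is impossible because $t\neq e^3$. Thus $b>0$.

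For any $f,f'$ we have
\[
W(f\vee f')+W(f\wedge f')-W(f)-W(f')=2b\ip{(f-f')_+}{g\,(f'-f)_+}.
\]
Therefore
\begin{equation}\label{super}
\ip{(f-f')_+}{g\,(f'-f)_+}=0\quad\text{whenever $f$ and $f'$ are maximizers.}
\end{equation}

Suppose $s_0=0$. Perturbing a maximizer $f$ by $\pm\min(f,1-f)$ shows that $g=0$ almost everywhere on $\{0<f<1\}^2$. Now $S(g)>0$, since the graphon equal to $t^{2/3}/e$ on a square of side $e/t^{1/3}$, and to $0$ elsewhere, is admissible. So $0<g<1$ on all four edges of a set of $4$-cycles $x,y,x',y'$ of positive measure. For almost all of them $g(x,x')=g(y,y')=0$. Then $(g_x-g_y)(y')$, $(g_y-g_x)(x')$ and $g(x',y')$ are all positive, contradicting \eqref{super}. Hence $s_0>0$, and we normalize $s_0=1$.
\end{proof}

Every maximizer satisfies $f=\sigma(a+b\,gf)$. In particular $g$ is bounded away from $0$ and $1$, and the maximizers form a compact subset of $L^2$. By \eqref{super} they are totally ordered. Let $\mu$ be the distribution of the row $g_x$, and let $X$ be its support. We call the points of $X$ \emph{types}. The map $f\mapsto\int f$ identifies $X$ with a compact subset of $\mathbb R$, which has at least two points.

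From now on we regard $g$ as a continuous function on $X\times X$, and integrals are taken with respect to $\mu$. We have
\begin{equation}\label{EL}
g=\sigma(u),\qquad u(y,z)=a+b\ip{g_y}{g_z},
\end{equation}
and $u$ is strictly increasing in each variable. Write $u_y=u(y,\cdot)$ and $\deg(y)=\int g_y$.

\begin{lemma}\label{tests}
For all types $x<x'$,
\begin{equation}\label{trap}
\int T(g_x,g_{x'})=0 .
\end{equation}
For every type $y$ and every bounded nondecreasing $\varphi\ge0$,
\begin{equation}\label{stab}
\frac b2\Big(\int\varphi\Big)^2\le b\ip\varphi{g\varphi}\le\int\frac{\varphi^2}{\sigma'(u_y)},
\qquad\quad
\frac b2\deg(y)^2\le2\int K(u_y).
\end{equation}
\end{lemma}

\begin{proof}
Using $H(\sigma(v))=K(v)-v\sigma(v)$ and $b\,gg_x=u_x-a$, we find $W(g_{x'})-W(g_x)=2\int T(g_x,g_{x'})$. This proves \eqref{trap}.

Two applications of Chebyshev's inequality for increasing functions give
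\[
\ip\varphi{g\varphi}\ge\int\varphi\int\varphi\deg\ge e\Big(\int\varphi\Big)^2,
\]
and $e\ge\frac12$. The upper bound on $b\ip\varphi{g\varphi}$ is the second-order condition for the maximum of $W$ at $g_y$. The last inequality follows from $0=W(0)\le W(g_y)=2\int K(u_y)-b\ip{g_y}{gg_y}$.
\end{proof}

Let $\top$ be the largest type. For a type $x<\top$, apply the notation of Section \ref{sec:def} to the interval $[u(x,y),u(\top,y)]$, so that $f,F,\Delta,h,\theta,\ldots$ become functions of $y$. By \eqref{EL} and \eqref{trap},
\begin{equation}\label{balance}
2h=b\,g\Delta,\qquad \int\theta\,d\pi=0,\qquad\text{where } d\pi=2h\Delta\,d\mu .
\end{equation}
In particular $h$ is increasing.

\begin{lemma}\label{isolated}
The type $\top$ is an isolated point of $X$.
\end{lemma}

\begin{proof}
Otherwise let $x\uparrow\top$, and let $\mathbb E$ denote the average with respect to $\pi$. Uniformly in $y$ we have $s=F(1-F)(1+o(1))$ and $6\theta=h(2F-1+o(1))$. Both $h$ and $F$ are increasing, so \eqref{balance} and Chebyshev's inequality give $\mathbb EF\le\frac12+o(1)$.

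Chebyshev's inequality is strict for strictly increasing functions. So by compactness there is $e'>e$ with $\ip{g_y}{gg_y}\ge e'\deg(y)^2$ for all $y$. Taking $\varphi=g_y$ in \eqref{stab} gives $be'\deg\le1/(1-F)$. Finally $\ip\Delta{g\Delta}\le\int\Delta^2\deg$, which says that $1\le\mathbb E(s\,b\deg)$. Hence $e'\le\mathbb EF+o(1)\le\frac12+o(1)$, a contradiction.
\end{proof}

\section{Pointwise estimates}\label{sec:pointwise}

By Lemma \ref{isolated}, $\top$ has mass $c>0$ and there is a second largest type $j$. From now on we take $x=j$ in \eqref{balance}. Thus $g(y,z)\le f(y)$ for $z\ne\top$, and $g(y,\top)=F(y)$. Split $b\deg(y)$ into
\[
Z(y)=b\int_{z\ne\top}g(y,z),\qquad Y(y)=bc\,F(y).
\]
Define
\[
C(y)=\frac{1-\rho}{h}\cosh^2(\max(w,0)),
\]
except that we put $C(y)=1$ if $y\neq\top$ and $k(y)\ge3$.

\begin{lemma}\label{budget}
For every type, $s\,(Z+\rho Y)\le C$. If $w(y)\le0$, then also $b\int\sigma'(u_y)\le2$.
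\end{lemma}

\begin{proof}
Recall that $s=(1-f)(1-\rho)/2h$. If $w\le0$, then $\varphi=\sigma'(u_y)$ is nondecreasing, and \eqref{stab} gives
\begin{equation}\label{lowbudget}
(1-f)Z+(1-F)Y\le b\int\sigma'(u_y)\le2 .
\end{equation}
If $w>0$, take $\varphi=\min(g_y,f(y))$ and put $Y'=bcf=\e^{w-h}Y$. Then \eqref{stab} gives
\[
(Z+Y')^2\le\frac{2(Z+\e^{2w}Y')}{1-f}.
\]
The arithmetic--geometric mean inequality gives $(Z+\e^{2w}Y')(Z+\e^{-2w}Y')\le\cosh^2 w\,(Z+Y')^2$. Since $\e^{-2w}Y'=\rho Y$, we obtain $Z+\rho Y\le2\cosh^2w/(1-f)$.

It remains to show that $s(Z+\rho Y)\le1$ when $k\ge3$. The function $\phi(v)=v/(1-\e^{-v})$ is increasing and $1$-Lipschitz, and $K/\sigma=\phi(K)$. Put $\phi_1=\phi(K(\beta))$ and $M=k/(1-\rho)$. The last inequality in \eqref{stab} gives
\[
(Z+Y)^2\le4\phi_1(Z+Y)+4M(1-\rho)Y .
\]
Completing the square, $Z+\rho Y\le M(1+\phi_1/M)^2$. We have $M\ge k$, $(1-f)\phi_1\le1-f/2$ and $(1-f)\phi_1^2\le1$. Therefore
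\[
s(Z+\rho Y)\le\frac{(1-f)(k+\phi_1)^2}{2hk}\le\frac{(1-f)k+2-f+1/k}{k+\ln(F/f)} .
\]
Now $(k+1)f-\ln f\ge1+\ln(k+1)$ and $F\ge1-\e^{-k}$. So the last fraction is at most $1$ if $\ln(k+1)\ge1+1/k-\ln(1-\e^{-k})$. This holds at $k=3$, where it reads $1.386\ldots\ge1.384\ldots$, and hence for all $k\ge3$.
\end{proof}

\emph{For the rest of this section we assume that $\delta:=u(j,\top)\ge0$.} The interval attached to $\top$ is $[\delta,\delta+2\ell]$, where $\ell=h(\top)$. Put $P=\tanh(\delta/2)$. The set $N=\{w\le0\}$ is an initial segment of $X$ that does not contain $\top$. Define
\[
\omega=\sup_{N}\frac{|\theta|}{1-C}.
\]

\begin{lemma}\label{low}
On $N$ we have $h\le1$, $C<1$ and $6|\theta|\le h(1-C)$. In particular $0<\omega\le\frac16$. If $\ell\le2$ and $h_0>0$ solves $h_0+h_0^2=\ell$, then
\begin{equation}\label{omega}
6\omega\le h_0\qquad\text{and}\qquad 6\omega\le\ell\,\frac{P+h_0/2}{P+h_0}.
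\end{equation}
\end{lemma}

\begin{proof}
Fix $y\in N$. Unlabeled quantities are evaluated at $y$, and $f+F\le1$. For $z\le y$ we have $\Delta(z)\le F\le1-f$. For $z\ge y$ we have $\Delta(z)\le1-f(z)\le1-f$. Moreover $\Delta(\top)\le1-g(j,\top)\le1-F$. So \eqref{lowbudget} gives $2h=b\int g_y\Delta\le2$.

Next, $1-C>1-k/h=|w|/h$, so Lemma \ref{theta} gives $6|\theta|\le h(1-C)$. Since $\theta(\top)>0$, \eqref{balance} shows that $\theta<0$ somewhere, so $\omega>0$.

Put $D=-u(y,\top)$ and $p=\tanh(D/2)=1-2F$. We claim that
\begin{equation}\label{gap}
-h\le D\le\delta,\qquad \ell\ge h+h^2\e^{D}.
\end{equation}
The first inequality restates $w\le0$. The second is clear if $y=j$. If $y<j$, then \eqref{trap} for the pair $y,j$ forces $u(y,z)+u(j,z)\ge0$ for some $z$, and hence for $z=\top$. For the third, $2\ell-2h=b\int(g_\top-g_y)\Delta\ge b\int\Delta^2$. Cauchy--Schwarz and Lemma \ref{budget} then give
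\[
4h^2\le b\int g_y^2\cdot b\int\Delta^2\le2\e^{-D}(2\ell-2h).
\]

By \eqref{id1}, $C\le2F/(1+h)$, so $1-C\ge(p+h)/(1+h)$. Suppose $D\ge0$. Then $h\le h_0$, $0\le p\le P$ and $|w|\le h(p+h/2)$. Hence
\[
\frac{6|\theta|}{1-C}\le h(1+h)\frac{p+h/2}{p+h}.
\]
The right side increases in $p$ and in $h$, so both bounds in \eqref{omega} hold for this $y$. Suppose $D<0$. Then $p\ge D/2$ and $|w|\le h(h+D)/2$. Using $h\le1$,
\[
\frac{6|\theta|}{1-C}\le\frac{h(1+h)(h+D)}{2h+D}\le\frac h2(1+h+hD)\le\frac\ell2 ,
\]
and $\ell/2$ is at most each of the bounds in \eqref{omega}.
\end{proof}

\begin{lemma}\label{high}
If $y\notin N$ and $y\ne\top$, then $\theta\ge\omega(1-1/C)$.
\end{lemma}

\begin{proof}
We may assume $k<3$, so that $h<3$. Since $h$ is increasing, Lemma \ref{low} gives $6\omega\le\min(h,1)$.

If $h\le1$, put $v=w/h$. Then $\theta/\omega\ge\kappa(h)v\ge v-h^2/15$. Using $k/(1-\e^{-k})\ge1+k/2$,
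\[
\frac1C\ge\Big(\frac1{1+v}+\frac h2\Big)\sech^2w\ge\frac{1-v^2}{1+v}+\frac h2\sech^21\ge1-v+\frac h5 .
\]
If $1\le h<3$, then $1/C\ge\sech^2w$, while
\[
\frac\theta\omega\ge\kappa(3)w\ge\frac{2w}3\ge\frac{w^2}{1+2w^2/3}\ge\tanh^2w .
\]
In both cases $\theta/\omega+1/C\ge1$.
\end{proof}

The type $\top$ needs separate treatment. Put
\[
\eta=\tanh\ell,\qquad \rho_0=\frac{1-P\eta}{1+\eta},\qquad
E=\begin{cases}(1-P)\rho_0&\ell\le5/4,\\ (1-P)\rho_0/2.2&5/4<\ell\le2,\\ 0&\ell>2.\end{cases}
\]

\begin{lemma}\label{top}
\begin{enumerate}
\item[(i)] $\rho(y)\ge\rho_0$ for $y\ne\top$, and $\rho(\top)\ge(1-\eta^2)\rho_0$.
\item[(ii)] $E\,C(\top)\le\rho_0$.
\item[(iii)] $\theta(\top)>\omega(1-E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $y\ne\top$, \eqref{id1} gives $\rho(y)\ge1-\sigma(\delta)(1-\e^{-2\ell})=\rho_0$. Also $\rho(\top)=(1-\eta)/(1+P\eta)$.

In the rest of the proof $w=w(\top)=\ln(\cosh\ell+P\sinh\ell)$.

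(ii) By \eqref{id1} and \eqref{id2},
\[
(1-P)\,C(\top)=\frac{2\cosh^2w\,(\cosh\ell-\cosh w)}{\ell\sinh\ell}.
\]
If $\cosh\ell\le\frac32$, this is at most its value at $w=0$, which is less than $1$. In general it is at most $8\cosh^3\ell/(27\ell\sinh\ell)$. This function of $\ell$ is log-convex. It is less than $1$ when $\cosh\ell=\frac32$, and equals $0.996\ldots$ at $\ell=\frac54$ and $2.17\ldots$ at $\ell=2$.

(iii) Put $v=w/\ell$, so that $6\theta(\top)\ge\ell\kappa(\ell)v$. Since $w$ is concave in $P$,
\[
v\ge v_0+(1-v_0)P,\qquad v_0=\ell^{-1}\ln\cosh\ell,
\]
and $v_0$ increases with $\ell$. If $\ell>2$, then $6\theta(\top)\ge\kappa(2)\ln\cosh2>1\ge6\omega$.

For $\ell\le\frac54$ we have $1-E=P+\zeta(1-P^2)$, where $\zeta=\eta/(1+\eta)=(1-\e^{-2\ell})/2$.

Let $\frac34\le\ell\le2$. The first bound in \eqref{omega} gives $\theta(\top)/\omega\ge v(1+h_0)/(1+\ell^2/15)$. The coefficient of $v$ is quasiconcave in $h_0$, so on an interval it is smallest at an endpoint. For $\frac34\le\ell\le\frac54$ we get
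\[
\theta(\top)/\omega\ge1.44\,(0.34+0.66P)>P+0.46(1-P^2)\ge1-E .
\]
For $\frac54<\ell\le2$ we get
\[
\theta(\top)/\omega\ge1.56\,(0.5+0.5P)>1-(1-P)^2/4.4\ge1-E .
\]

Finally let $\ell\le\frac34$, so that $h_0\le\frac12$ and $\ell/2\le\zeta\le\ell/(1+\ell)\le h_0$. By the second bound in \eqref{omega} and $1/\kappa\le1+\ell^2/15$, it suffices to prove
\[
G:=2v-(1-E)\frac{2P+h_0}{P+h_0}>\frac{2\ell^2}{15}.
\]
Since $\tanh$ is concave on $[0,\infty)$,
\[
2v\ge P+\frac{P+\eta}{1+P\eta}\ge2P+\zeta(1-P^2)\big(1+\zeta(1-P)\big).
\]
Using $h_0/(P+h_0)\ge h_0/(1+h_0)\ge\ell^2/2$, we conclude that
\[
G\ge\frac{P\,(h_0-\zeta(1-P^2))}{P+h_0}+\zeta^2(1-P)(1-P^2)
\ge\frac{\ell^2}4\big(2P^3+(1-P)(1-P^2)\big).
\]
The last cubic exceeds $0.6$ on $[0,1]$, so $G\ge0.15\,\ell^2$.
\end{proof}

\section{Cost-benefit analysis}\label{sec:cost}

The identity $\int\theta\,d\pi=0$ says that the cost of the types with $\theta<0$ exactly cancels the benefit from the others. If $\delta\ge0$, the estimates above make the benefit strictly larger.

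\begin{proposition}\label{bipodal}
Every optimal graphon over $\Omega$ is bipodal, with $0<q<d<r<1$ and $d<\frac12$, and its parameters satisfy \eqref{E1} and \eqref{E2}.
\end{proposition}

\begin{proof}
Suppose that $\delta\ge0$. For $y\ne\top$ put $\chi(y)=\min(1,1/C(y))$ and $\lambda(y)=\chi(y)^2$. Put $\chi(\top)=E$ and $\lambda(\top)=E^2/\rho_0$. Then
\[
\theta/\omega\ge1-2\chi+\lambda C
\]
on all of $X$, with strict inequality at the atom $\top$. On $N$ this is the definition of $\omega$. At $\top$ it is Lemma \ref{top}. Elsewhere it follows from $\theta>0$ if $C\le1$, and from Lemma \ref{high} if $C>1$.

Let $\rho(y,z)=1$ for $z\ne\top$, and $\rho(y,\top)=\rho(y)$. Lemma \ref{budget} says that
\[
2h(y)\Delta(y)C(y)\ge b\,\Delta(y)^2\int g(y,z)\rho(y,z)\,d\mu(z).
\]
Together with \eqref{balance}, this gives
\[
0>\int(1-2\chi+\lambda C)\,d\pi\ge\frac b2\iint g(y,z)J(y,z),
\]
where
\[
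J(y,z)=2\big(1-\chi(y)-\chi(z)\big)\Delta(y)\Delta(z)+\lambda(y)\rho(y,z)\Delta(y)^2+\lambda(z)\rho(z,y)\Delta(z)^2 .
\]
Unless $y=z=\top$, Lemma \ref{top}(i) gives $\lambda(y)\rho(y,z)\lambda(z)\rho(z,y)\ge\chi(y)^2\chi(z)^2$. Hence
\[
J(y,z)\ge2(1-\chi(y))(1-\chi(z))\Delta(y)\Delta(z)\ge0 .
\]
Also $J(\top,\top)\ge2\Delta(\top)^2\big((1-E)^2-E^2\eta^2\big)\ge0$, because $E\le1/(1+\eta)$. This is a contradiction.

So $u(j,\top)<0$. If there were a type $y<j$, then $u_y$ and $u_j$ would be negative everywhere. Then $T(g_y,g_j)<0$ everywhere, contrary to \eqref{trap}. Thus $X=\{j,\top\}$, and \eqref{E1} and \eqref{E2} are \eqref{EL} and \eqref{trap}.
\end{proof}

\section{Uniqueness and analyticity}\label{sec:unique}

Let $\cS$ be the set of all solutions of \eqref{E1} and \eqref{E2} with $0<c<1$, $0<q<d<r<1$, $d\le\frac12$ and $\eps\ge\frac12$. We do not assume that they are optimal. Equation \eqref{E1} says that \eqref{EL} holds for some $a$ and some $b>0$. Together with \eqref{E2}, it says that $(c,q,d,r)$ is a critical point of $\cL=S+a\eps+b\tau/3$.

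Number the podes so that $c_1=1-c$, $c_2=c$ and $(g_{11},g_{12},g_{22})=(q,d,r)$. Subscripts $1$ and $2$ on the quantities of Section \ref{sec:def} refer to the intervals $[u_{11},u_{12}]$ and $[u_{12},u_{22}]$. We have $w_1<0$, and hence $w_2>0$ by \eqref{E2}. In this section we write
\[
h=h_2,\quad w=w_2,\quad z=-w_1,\quad m=\frac{c_1}{c_2},\quad \xi=\frac{\Delta_1}{\Delta_2},\quad \nu=\frac{h_1}{h},\quad \bar\nu=\frac{1+\nu}2 .
\]
Then \eqref{E1} and \eqref{E2} read
\begin{equation}\label{EE}
\nu=\frac{d+m\xi q}{r+m\xi d},\qquad \theta_2=m\xi\nu|\theta_1| .
\end{equation}

\begin{lemma}\label{shape}
On $\cS$ we have $m<1$, $w<z$, $d<\frac12$, $\xi<\nu<1$, and
\[
\e^{-h}<\nu<\e^{-\bar\nu h},\qquad h_1+z<h,\qquad \sinh z<(1-\nu)\sinh h_1,\qquad \xi\ge\frac{\nu^2}{\sh(h/2)} .
\]
In particular $h_1<0.56$ and $\sh(h_1)<1.054$. If $\nu\ge\frac12$, then $h<0.93$ and $\xi\ge0.96\nu^2$.
\end{lemma}

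\begin{proof}
By \eqref{EE}, $\nu<1$. Put $R_i=\sh(h_i)/\sh(w_i)$. We claim that $R_2\ge R_1$. This is clear if $w\le z$. If $w>z$, then $r>1-q$. Hence
\[
h-w=\ln\frac rd\ge\ln\frac{1-q}{1-d}=h_1-z,
\]
and the claim follows from the log-convexity of $\sh$. By \eqref{id2},
\[
T_i=(g_{1i}+g_{2i}-1)\,h_i(R_i-1)=w_i(1-1/R_i).
\]
The first expression and \eqref{E2} show that $\sum_ic_i(g_{1i}+g_{2i}-1)<0$. That is, the two degrees have sum less than $1$. Since $\eps\ge\frac12$, this forces $c>\frac12$. So $T_2<|T_1|$, and the second expression gives $w<z$.

Thus $|u_{12}|<u_{22}<|u_{11}|$. Since $h>h_1$, this gives $u_{12}<0$. It also shows that the mean of $\sigma'$ is larger on the second interval than on the first, so $\xi<\nu$.

The M\"obius function $v\mapsto(d+vq)/(r+vd)$ equals $\xi$ at $v=-1$ and $\nu$ at $v=m\xi\in(0,1)$. It is therefore increasing, which gives
\[
qr>d^2,\qquad \frac dr<\nu<\frac{q+d}{r+d}<\sqrt{\frac qr}.
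\]
Since $r/d=\e^{h-w}$ and $d/q=\e^{h_1+z}$, the first two displayed claims follow. Next,
\[
\sinh z/\sinh h_1=1-q-d<1-\nu,
\]
because $r+d>1$. Finally,
\[
\xi=\frac{1-\e^{-h_1-z}}{\e^{h-w}-1}\ge\frac{1-\e^{-h_1}}{\e^h-1}\ge\frac{\nu\,\e^{-\bar\nu h}}{\sh(h/2)}.
\]
The numerical bounds follow from $h<2\ln(1/\nu)/(1+\nu)$.
\end{proof}

\begin{proposition}\label{hessian}
At every point of $\cS$, the differentials $d\eps$ and $d\tau$ are independent, and the Hessian of $\cL$ is negative definite on their common kernel.
\end{proposition}

\begin{proof}
Independence holds because $u$ is not constant. Let $Q$ be half the Hessian.

\emph{Step 1: a basis.} Identify the podes with the points $0$ and $1$ of a line, and extend each symmetric $2\times2$ array to a function that is affine in each variable. Then $\eps$ and $\tau$ depend on the measure $\mu$ only through its first two moments. Let $X_1$ be the variation that moves pode $i$ with velocity $1/c_i$ and changes $c$ at rate $-2$. The derivative of $\mu$ is the functional
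\[
\Lambda\varphi=\varphi'(0)+\varphi'(1)-2\varphi(1)+2\varphi(0),
\]
which annihilates quadratics. Let $X_2$ fix $c$ and change $g$ at the rate $\psi$, where
\[
\psi_{11}=1/c_1,\qquad \psi_{12}=-\bar\nu/c_2,\qquad \psi_{22}=m\nu/c_2 .
\]
Since $\iint\psi=\iint u\psi=0$, the vectors $X_1,X_2$ form a basis of the common kernel.

Put $\alpha_{ij}=s_j/\sigma'(u_{ij})-1$, and let $\Phi(v)=\frac12W(g(v,\cdot))$. Then $\Phi$ is stationary at both podes, and its second derivative at pode $i$ is $\Phi''_i=-\sum_j2c_jh_j\Delta_j\alpha_{ij}$. Applying $\Lambda$ to column $j$ of $H(g)$ gives $-2T_j$. We also have $2\partial_fT=\Delta/\sigma'(\beta)-2h$ and $2\partial_FT=\Delta/\sigma'(\gamma)-2h$. It follows that
\begin{align*}
Q(X_1)&=\sum_i\frac{\Phi''_i}{c_i}+(\Lambda\otimes\Lambda)H(g)
=4(T_2-T_1)-\sum_{i,j}2h_j\alpha_{ij}\Big(\Delta_i+\frac{c_j}{c_i}\Delta_j\Big),\\
Q(X_1,X_2)&=\sum_jc_j\Lambda\big[H'(g(\cdot,j))\psi(\cdot,j)\big]=-\sum_{i,j}2c_jh_j\alpha_{ij}\psi_{ij},\\
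Q(X_2)&=-\frac12\iint\frac{\psi^2}{\sigma'(u)}+b\sum_ic_i\ip{\psi_i}{g\psi_i}.
\end{align*}
By \eqref{id3}, $(\alpha_{11},\alpha_{21},\alpha_{12},\alpha_{22})=(\alpha_1^+,\alpha_1^-,\alpha_2^-,\alpha_2^+)$, where $\alpha_j^\pm=\sh(h_j)\e^{\pm|w_j|}-1$. Thus
\[
Q(X_1)=-2h\Delta_2N_1,\qquad Q(X_1,X_2)=-2hV,\qquad Q(X_2)=-N_2/s_2,
\]
where the last equation defines $N_2$, and
\begin{align*}
N_1&=2\xi\nu\alpha_1^++\nu(1+m\xi)\alpha_1^-+(\xi+1/m)\alpha_2^-+2\alpha_2^+-4\theta_2-4\xi\nu|\theta_1|,\\
V&=\nu\alpha_1^+-m\nu\bar\nu\alpha_1^--\bar\nu\alpha_2^-+m\nu\alpha_2^+ .
\end{align*}
We must show that $N_1,N_2>0$ and $V^2<N_1N_2$. Put
\[
A_j=\sh(h_j)\cosh w_j-1\ge h_j^2/6,\qquad A=\sh(h)-1\le A_2 .
\]

\emph{Step 2: $N_1\ge1.7A$.} Let $\Theta_j=6|\theta_j|$ and $n_j^\pm=\alpha_j^\pm\mp\Theta_j$. The average of $n_j^+$ and $n_j^-$ is $A_j$, and $n_j^+\ge n_j^-$ by Lemma \ref{theta}. Also $n_j^-\ge0$. To see this, reflect the interval if necessary so that $w_j>0$, and let $\varphi(v)=-H(f_j+v\Delta_j)$. Integration by parts gives
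\[
2h_j\Delta_jn_j^-=\varphi''(0)+4\varphi'(0)+2\varphi'(1)-6\varphi(1)+6\varphi(0)=\int_0^1v(1-v)^2\varphi''''(v)\,dv>0 .
\]
Substituting $n_j^\pm$ into $N_1$ and using \eqref{EE}, we obtain
\[
N_1\ge(3+\xi)A_2+3\xi\nu A_1-\nu\Theta_1\Big(1-\frac\xi3+m\xi\Big(\xi-\frac13\Big)\Big).
\]
The midpoints of the two intervals have opposite signs and are $2\bar\nu h$ apart. Hence $\Theta_1/\nu+\Theta_2\le\bar\nu h^2$, that is, $\nu\Theta_1(1+m\xi\nu^2)\le\nu^2\bar\nu h^2$. Also $\xi\le\nu$ implies $\xi-\frac13\le\nu^2(1-\xi/3)$. Therefore
\[
N_1\ge1.7A+\frac{h^2}6\Big[1.3+\xi(1+\nu^2+4\nu^3)-3\nu^2(1+\nu)\Big].
\]
For $\nu\le\frac12$ the bracket is clearly positive. For $\nu\ge\frac12$ it is at least
\[
1.3-2.04\nu^2-3\nu^3+0.96\nu^4+3.84\nu^5 .
\]
This polynomial has one positive critical point, near $0.77$, and its value there exceeds $0.09$.

\emph{Step 3: $N_2\ge0.43\sh(h)(1+m\nu^2)^2$.} We have $2m\bar\nu^2\le1+m^2\nu^2$ and $z>w$. So by \eqref{id3},
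\[
s_2\iint\frac{\psi^2}{\sigma'(u)}=\sh(h)\e^{-w}\big(\e^{2z}+2m\bar\nu^2+m^2\nu^2\e^{2w}\big)\ge\sh(h)\big(1+2m\bar\nu^2+m^2\nu^2\big).
\]
Let $\varphi(v,v')=qv^2-2dvv'+rv'^2$. By \eqref{EL}, $bc_2s_2=1/(r+m\xi d)$. Since $\varphi\le d(v-v')^2+\Delta_2v'^2$, \eqref{EE} gives $bc_2s_2\varphi\le\nu(v-v')^2+(1-\nu)v'^2$. Hence
\[
s_2b\sum_ic_i\ip{\psi_i}{g\psi_i}=bc_2s_2\big[m\varphi(1,\bar\nu)+m^2\varphi(\bar\nu,\nu)\big]\le m(1+m\nu)(\bar\nu^2-\nu^2).
\]
Combining the two estimates,
\[
2N_2\ge\sh(h)\Big[(1+m\nu^2)^2-\tfrac12m^2\nu(1-\nu)^2(1+2\nu)\Big].
\]
The subtracted term is less than $0.14$, which proves the claim.

\emph{Step 4: $V^2<0.73\,A\sh(h)(1+m\nu^2)^2$.} By Steps 2 and 3, this will finish the proof. First, $V\ge-\bar\nu\alpha_2^-\ge-\bar\nu A$. This settles the case $V\le0$, since either $\bar\nu\le\frac34$ or $A<\frac15$.

For the upper bound, write $\alpha_j^\pm=A_j\pm\sh(h_j)\sinh|w_j|$. We have $\sh(h_1)\cosh z\le\sh(h_1+z)\le\sh(h)$, so $A_1\le A_2$. Since $0\le\nu(1-m\bar\nu)\le\bar\nu-m\nu$, the terms $A_j$ make a nonpositive contribution to $V$. By Lemma \ref{theta} and \eqref{EE}, $w\le m\nu^2z/\kappa(h)$. As $w<z$, it follows that $\sinh w\le m\nu^2\sinh z/\kappa(h)$. Lemma \ref{shape} now gives
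\[
V\le1.054\,\nu^2(1-\nu)h\Big[1.054(1+m\bar\nu)+m\nu(\bar\nu+\nu)\frac{\sh(h)}{\kappa(h)}\Big].
\]
Put $\Sigma=\sqrt{6A\sh(h)}/h\ge1$. Then $\sh(h)/\Sigma\le\sqrt{1+h^2/6}$, so
\[
\frac{\sh(h)}{\kappa(h)\Sigma}\le\Big(1+\frac{h^2}{15}\Big)\sqrt{1+\frac{h^2}6}\le\e^{h/2}<\frac1\nu .
\]

If $\nu\ge\frac12$, the second expression in this chain is at most $1.14$. The bracket in the bound for $V$ is then at most
\[
\Sigma\big[1.054+m(0.527+1.097\nu+1.71\nu^2)\big]\le2.2\,\Sigma\,(1+m\nu^2),
\]
while $\nu^2(1-\nu)\le\frac4{27}$. If $\nu\le\frac12$, the bracket is at most $\Sigma(1.054+2.05m)\le2.5\,\Sigma\,(1+m/4)$, while $\nu^2(1-\nu)(1+m/4)\le(1+m\nu^2)/8$. In both cases $V\le0.345\,h\Sigma\,(1+m\nu^2)$, and $6(0.345)^2<0.73$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On $\cS$, Chebyshev's inequality gives $\tau\ge\eps\int\deg^2>\eps^3$. Also $\tau\le(\iint g^2)^{3/2}<\eps^{3/2}$. So $(\eps,\tau)$ maps $\cS$ to $\Omega$. By Proposition \ref{hessian} the bordered Hessian of the Lagrange system is nonsingular. Since $d<\frac12$ on $\cS$, the implicit function theorem shows that this map is a local homeomorphism with analytic local inverses.

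The map is also proper. Take a sequence in $\cS$ whose image converges in $\Omega$, and use Lemma \ref{shape}. If $h\to\infty$, then $(q,d,r)\to(0,0,1)$, because $h_1$ is bounded and $|u_{12}|<u_{22}<|u_{11}|$. This would give $\tau-\eps^{3/2}\to0$. If $h\to0$ or $c\to1$, then $\tau-\eps^3\to0$. So $h$ and $c$ stay in compact subsets of $(0,\infty)$ and $[\frac12,1)$. Since $|u_{12}|<h$ and $\e^{-h}<\nu<1$, a subsequence converges in $\cS$.

As $\Omega$ is simply connected, $\cS$ is a disjoint union of finitely many sheets, each mapped homeomorphically onto $\Omega$. To count them, fix $e>\frac12$ and let $t\downarrow e^3$ along any sheet. As above, $h$ stays bounded. The degrees of the two podes differ by at least $c(r-d)\ge\frac12(e-\frac12)$, and $\int\deg^2\to e^2$. Hence $c\to1$. At $c=1$, the equations $\eps=e$, \eqref{E2} and \eqref{E1} become
\[
r=e,\qquad T(d,r)=0,\qquad \frac{L(d)-L(q)}{L(r)-L(d)}=\frac dr .
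\]
With $d\le\frac12$ they have a single solution, in which $d=1-e$. So all sheets have the same limit. The Jacobian of these equations in $(r,d,q)$ is triangular, and its diagonal is nonzero because $\partial_dT=h(\sh(h)-1)$ there. Near the limit, the solutions of the three equations therefore form one analytic curve parametrized by $c$. Along this curve $\tau$ is analytic and nonconstant, so it is one-to-one for $c<1$ close to $1$. Hence there is at most one sheet.

By Proposition \ref{bipodal}, every optimal graphon over $\Omega$ belongs to $\cS$. So there is exactly one sheet, and it consists of the optimal graphons. The inequalities in the theorem come from Lemma \ref{shape} and $r>e$.
\end{proof}

Corollary \ref{phase} follows, since $S$ and all subgraph densities are analytic functions of $(c,q,d,r)$.

\begin{proof}[Proof of Theorem \ref{tail}]
Let $g$ be a minimizer and put $e=\eps(g)$. We have $\tau(g)=t$, since otherwise mixing $g$ with the constant $p$ would lower $I_p$. Hence $g$ is optimal for $(e,t)$, and $e\ge t^{2/3}\ge\frac12$. If $e\ge t^{1/3}$, Jensen's inequality and $p<t^{1/3}$ show that $g$ is the constant $t^{1/3}$. If $e=t^{2/3}$, then $g$ is the indicator function of a square \cite{RS2}. In all other cases $(e,t)\in\Omega$, and Theorem \ref{main} applies. The formula for the minimum follows.
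\end{proof}

\section{Summary}

Above the Erd\H{o}s--R\'enyi curve, and for $e\ge\frac12$, a typical graph consists of a dense part holding more than half of the vertices and a sparser remainder. This structure varies analytically all the way to the clique on the upper boundary. The proof of bipodality does not require the optimizer to be close to a known graphon. It uses only the fact that every row is a global maximizer of the worth.

We have not treated $e<\frac12$, and the threshold is sharp for our method. The key conclusion $d<\frac12$ is false just above the Erd\H{o}s--R\'enyi curve when $e<\frac12$, where $d$ is close to $1-e$ \cite{KRRS2}. We end with three questions that this paper does not answer.
\begin{enumerate}
\item Is every optimal graphon with $e<\frac12$ and $t>e^3$ bipodal?
\item In Theorem \ref{tail}, is the minimizing edge density always unique?
\item Does the comparison of the two highest rows extend to larger cliques? Their worth is still supermodular, but it is no longer quadratic apart from the entropy term.
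\end{enumerate}

\end{document}
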